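\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Thm]{Example}
\newcommand{\E}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}

\begin{document}

\title[The distribution of the optimal assignment]{The distribution of the optimal assignment\\ in a random matrix with zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the joint distribution of the positions and values of the nonzero entries in the optimal $k$-assignment of an $m\times n$ matrix which is zero on an arbitrary set and has independent exponential entries of rates $r_ic_j$ elsewhere. The positions are distributed as the corners of a region in an urn process, and the values are explicit integrals. Taking expectations gives the formula of Linusson and W\"astlund. For unit rates we deduce that the optimal cost has variance $O(1/n)$, uniformly in the set of zeros. For the classical $n\times n$ problem we obtain a Berry--Esseen bound of order $n^{-1/2}$ and a large deviation principle.
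\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Let $A=(a_{i,j})$ be a nonnegative $m$ by $n$ matrix, and let $1\le k\le\min(m,n)$. By a \emph{$k$-assignment} we mean $k$ positions lying in distinct rows and distinct columns. Its \emph{cost} is the total of the entries at these positions. We write $C$ for the least possible cost, and call an assignment that attains it \emph{optimal}.

Fix a set $Z$ of positions and positive \emph{weights} $r_1,\dots,r_m$ and $c_1,\dots,c_n$. Throughout, the entries in $Z$ are zero, and the others are independent, $a_{i,j}$ being exponential of rate $r_ic_j$. A \emph{covering} is a set of rows and columns whose union contains $Z$, and a \emph{partial $(k-1)$-covering} is a subset of a covering of size $k-1$. Linusson and W\"astlund \cite{LW00} conjectured that for unit weights
\begin{equation}\label{eq:cover}
\E C=\sum_{\substack{i,j\ge0\\ i+j<k}}\frac{p_{i,j}}{(m-i)(n-j)},
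\end{equation}
where $p_{i,j}$ is the proportion of partial $(k-1)$-coverings among the sets of $i$ rows and $j$ columns. Their main theorem is the case in which $Z$ contains a $(k-1)$-assignment.

They later proved \eqref{eq:cover} for all $Z$ \cite{LW04}. The case $Z=\emptyset$, conjectured in \cite{P98,CS99}, was proved independently by Nair, Prabhakar and Sharma \cite{NPS05}, and implies the $\zeta(2)$ limit of Aldous \cite{A01}. The formula was extended to general weights in \cite{LW03,W05a}, which settled a conjecture of Buck, Chan and Robbins \cite{BCR02}.

Beyond the expectation, the exact results we know of concern special sets $Z$. When $Z$ contains a $(k-1)$-assignment, the Laplace transform of $C$ is given in \cite{LW07}. When $Z$ is empty, W\"astlund found formulas for all moments \cite{W05b,W10}, and recently, for unit weights, a recursion for the moment generating function \cite{W26}. Small cases had been computed in \cite{AS02}. The distribution of the \emph{location} of the optimal assignment in a matrix with zeros is the subject of a conjecture of W\"astlund \cite{W11}.

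\subsection{The Main Theorem}
Let $A^*$ be obtained from $A$ by keeping the entries of an optimal $k$-assignment and replacing all others by zero. Almost surely, different sets of positions outside $Z$ have different sums, so $A^*$ is well defined. Its entries add up to $C$. We shall find the distribution of the whole matrix $A^*$, for all $k,m,n,Z$ and all weights.

We use the two-dimensional urn process of \cite{BCR02,W05a}, with the addition that a column may be drawn more than once. Row $i$ is \emph{drawn} at an exponential time $x_i$ of rate $r_i$. Column $j$ \emph{rings} at the times $y_j<y_j'<\cdots$ of a Poisson process of rate $c_j$. All rows and columns are independent, and we ignore the null event that two times coincide. Put $Y(t)=\{j:y_j\le t\}$. Let $R$ be the set of $(x,t)\in[0,\infty)^2$ such that the rows drawn by time $x$, together with $Y(t)$, form a partial $(k-1)$-covering. This is the region under a staircase. We call the position $(i,j)$ a \emph{corner} if $(x_i,y_j)$ is a maximal point of the closure of $R$.

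For a set $I$ of rows, let $r(I)$ be its total weight, and let $\Gamma(I)$ be the set of columns that have a zero in some row of $I$. For a set $Y$ of columns, put
\[
\delta_Y(I)=|I|-|Y\cup\Gamma(I)|-(m-k).
\]
This is $k$ minus the size of the covering formed by the rows outside $I$ and the columns in $Y\cup\Gamma(I)$. We call $I$ \emph{$Y$-critical} if it is minimal under inclusion subject to $\delta_Y(I)\ge0$. If there are $Y$-critical sets, let $I(Y)$ be the one for which $\min_{i\in I}x_i$ is largest, where $\min\emptyset=\infty$. It is unique by Lemma \ref{L:critical}. We abbreviate $I(Y(t))$ to $I(t)$.

\begin{Thm}[Main Theorem]\label{T:main}
Define the matrix $B=(b_{i,j})$ by
\begin{equation}\label{eq:main}
b_{i,j}=\int_{y_j}^{y_j'}\frac{\one[j\notin\Gamma(I(t))]}{r(I(t))}\,dt
\quad\text{if $(i,j)$ is a corner,}
\end{equation}
and $b_{i,j}=0$ otherwise. The integrand is read as zero when $I(t)$ does not exist. Then $A^*$ has the same distribution as $B$. In particular, the set of nonzero positions of the optimal $k$-assignment is distributed as the set of corners.
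\end{Thm}

\begin{Example}\label{E:empty}
Let $Z$ be empty. Then $I(Y)$ exists when $|Y|\le k$, and consists of the last $m-k+|Y|$ rows to be drawn. The corners pair the $l$th column to ring with the $(k+1-l)$th row to be drawn, for $1\le l\le k$. Let $N(t)$ be the number of columns that have rung by time $t$, and $N_1(t)$ the number that have rung exactly once. For unit weights, $C$ is distributed as
\[
\int_0^\infty\frac{N_1(t)}{m-k+N(t)}\,\one[1\le N(t)\le k]\,dt.
\]
In the classical case $k=m=n$ we write $C_n$ for the cost. With the convention $0/0=0$,
\begin{equation}\label{eq:classical}
C_n\overset{d}{=}\int_0^\infty\frac{N_1(t)}{N(t)}\,dt.
\end{equation}
The integrand has mean $(1-e^{-nt})\,te^{-t}/(1-e^{-t})=\sum_{l=1}^n te^{-lt}$, and Parisi's formula $\E C_n=\sum_{l=1}^n l^{-2}$ follows.
\end{Example}

\begin{Example}
Take $k=m=n=2$, $Z=\{(1,1)\}$ and unit weights. The corners are $(2,1)$ and $(1,2)$ exactly when $x_1<x_2$ and $y_1<y_2$, which has probability $1/4$. Given this event, $b_{2,1}=\min(y_1',y_2)-y_1$ and $b_{1,2}=(y_2'-y_2)/2$ are independent exponentials of rate 2. In the matrix, $(a_{1,2},a_{2,1})$ indeed has density $e^{-2a_{1,2}-2a_{2,1}}$ on the event $a_{1,2}+a_{2,1}<a_{2,2}$.
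\end{Example}

The idea that the urn process should also locate the assignment is W\"astlund's \cite{W11}. He works with a related ``passenger model'', and we do not translate our result into that language. Our proof changes variables to an extremal dual solution and sums over trees. Mordant \cite{M26} used such a change of variables, together with a triangularized matrix-tree determinant, to prove a central limit theorem for square matrices with uniform entries. Product formulas for related tree sums appear in \cite{EW04}. What we add is the treatment of arbitrary zeros, and the exact identification of the resulting density with that of the urn process.

Section \ref{S:critical} develops the combinatorics of the process, and Section \ref{S:proof} proves the Main Theorem without using \eqref{eq:cover}. In Section \ref{S:consequences} we recover \eqref{eq:cover}, find the Laplace transform of $C$ for every $Z$, and bound the variance. In Section \ref{S:asymptotics} we derive limit theorems from \eqref{eq:classical}.

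\section{Critical sets and the urn process}\label{S:critical}

Since $|Y\cup\Gamma(I)|$ is submodular in $I$, we have
\begin{equation}\label{eq:super}
\delta_Y(I\cap I')+\delta_Y(I\cup I')\ge\delta_Y(I)+\delta_Y(I').
\end{equation}
Deleting a row lowers $\delta_Y$ by at most 1, and $\delta_Y(\emptyset)\le0$. Hence $\delta_Y(I)=0$ for every $Y$-critical set $I$. Put $x(I)=\min_{i\in I}x_i$, and call the row attaining this minimum the \emph{first row} of $I$. Let
\[
\xi(Y)=\max\{x(I):\delta_Y(I)\ge1\},\qquad S(Y)=\{i:x_i>\xi(Y)\},
\]
where an empty maximum is 0. Rows $X$ and columns $Y$ form a partial $(k-1)$-covering exactly when some $I$ disjoint from $X$ has $\delta_Y(I)\ge1$. Therefore
\begin{equation}\label{eq:R}
R=\{(x,t):t\ge 0,\ 0\le x<\xi(Y(t))\}.
\end{equation}

\begin{Lemma}\label{L:critical}
If there is a $Y$-critical set, then $S(Y)$ contains exactly one. This set is the unique maximizer $I(Y)$ of $x(I)$ among the $Y$-critical sets.
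\end{Lemma}

\begin{proof}
If $\xi(Y)=0$, then $S(Y)$ contains every row. Otherwise take a set attaining the maximum $\xi(Y)$ and delete its first row. This leaves a subset of $S(Y)$ with $\delta_Y\ge0$. In both cases $S(Y)$ contains a critical set. By definition, $\delta_Y\le0$ on all subsets of $S(Y)$. So if $I,I'\subseteq S(Y)$ are critical, then $\delta_Y(I\cap I')\ge0$ by \eqref{eq:super}, and $I=I'$ by minimality. Finally, $x(I)>\xi(Y)$ holds exactly when $I\subseteq S(Y)$.
\end{proof}

\begin{Lemma}\label{L:step}
Let $j\notin Y$ and $Y'=Y\cup\{j\}$. In {\rm(a)} and {\rm(b)}, suppose that $I'=I(Y')$ exists.
\begin{enumerate}
\item[(a)] If $j\in\Gamma(I')$, then $\xi(Y)=\xi(Y')$, and $I(Y)$ is the only $Y$-critical subset of $I'$.
\item[(b)] If $j\notin\Gamma(I')$ and $i$ is the first row of $I'$, then $\xi(Y)=x_i>\xi(Y')$, and $I(Y)$ is the only $Y$-critical subset of $I'\setminus\{i\}$.
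\item[(c)] If $I(Y)$ exists and $j\in\Gamma(I(Y))$, then $I(Y')$ exists and equals $I(Y)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\delta_Y(I)=\delta_{Y'}(I)+\one[j\notin\Gamma(I)]$, so $\xi(Y)\ge\xi(Y')$. Suppose that $I\subseteq S(Y')$ and $\delta_Y(I)\ge1$. Then $j\notin\Gamma(I)$ and $\delta_{Y'}(I)=0$, and the latter gives $I\supseteq I'$ by Lemma \ref{L:critical}.

In case (a) there is thus no such $I$, and $\xi(Y)=\xi(Y')$. The set $I'$ lies in $S(Y)$ and has $\delta_Y(I')=0$, so it contains a $Y$-critical set, and Lemma \ref{L:critical} applies. In case (b), $I'$ is itself the smallest such $I$, so $\xi(Y)=x(I')=x_i$. Now $I'\setminus\{i\}$ lies in $S(Y)$ and has $\delta_Y\ge0$, and we conclude in the same way.

In case (c), $\delta_{Y'}(I(Y))=0$, so $I(Y')$ exists. It contains $I(Y)$ by (a) and (b), and equals it by minimality.
\end{proof}

Thus $I(Y)$ increases with $Y$ for as long as it exists. By \eqref{eq:R}, the corners correspond to the drops of $\xi(Y(t))$. A drop requires $\xi(Y)>0$, and then $I(Y')$ exists. Hence
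\begin{equation}\label{eq:corner}
\begin{gathered}
\text{$(i,j)$ is a corner if and only if $I(y_j)$ exists,}\\
\text{$j\notin\Gamma(I(y_j))$, and $i$ is the first row of $I(y_j)$.}
\end{gathered}
\end{equation}
In particular the corners lie outside $Z$, and $b_{i,j}>0$ at each of them. If column $j$ has no corner, the integral in \eqref{eq:main} vanishes. So this integral is always the sum of column $j$ of $B$.

\subsection{Effective rings}
Write $[n]=\{1,\dots,n\}$. Define the set of \emph{closed} columns by
\[
J(t)=\Gamma(I(t))\cup\{j:y_j'\le t\},
\]
with $J(t)=[n]$ if $I(t)$ does not exist. A ring is \emph{effective} if its column was not closed just before it, and \emph{idle} otherwise. Let the effective rings occur at times $t_1<\dots<t_p$ in columns $j_1,\dots,j_p$. Clearly $p\le2n$. Put $t_0=0$, $t_{p+1}=\infty$, and
\[
Y_s=\{j_1,\dots,j_s\},\qquad I_s=I(Y_s).
\]
Let $J_s$ consist of $\Gamma(I_s)$ and the columns occurring twice among $j_1,\dots,j_s$, with $J_s=[n]$ if $I_s$ does not exist. These sets increase with $s$.

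\begin{Lemma}\label{L:idle}
For $t_s\le t<t_{s+1}$ we have $J(t)=J_s$, and either $I(t)=I_s$ or neither set exists.
\end{Lemma}

\begin{proof}
If $I_s$ does not exist, then neither does $I(t)$, since $Y_s\subseteq Y(t)$. Otherwise we use induction over the rings. Consider a ring at a time $t\in[t_s,t_{s+1})$. By the induction hypothesis, every column with an idle ring at or before time $t$ belongs to $J_s$, which is contained in $Y_s\cup\Gamma(I_s)$. Hence $Y(t)\setminus Y_s\subseteq\Gamma(I_s)$, and repeated use of Lemma \ref{L:step}(c) gives $I(t)=I_s$. A column that has rung twice has had an idle ring or two effective ones, so $J(t)=J_s$.
\end{proof}

Let $\gamma_s$ be the total weight of the columns outside $J_s$, and condition on the row times. By the lemma, after $s$ effective rings the next one occurs in column $j\notin J_s$ at rate $c_j$. So for each sequence $j_1,\dots,j_p$ with $j_s\notin J_{s-1}$ and $J_p=[n]$, the density of $(t_1,\dots,t_p)$ on the event that this sequence occurs is
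\begin{equation}\label{eq:rings}
\prod_{s=1}^p c_{j_s}\exp\bigl(-\gamma_{s-1}(t_s-t_{s-1})\bigr).
\end{equation}

\section{Proof of the Main Theorem}\label{S:proof}

Until Section \ref{S:general} we assume that $k=n<m$. Then $\delta_Y([m])\ge0>\delta_Y(\emptyset)$, so $I(Y)$ always exists and is nonempty. Since $Y_p\cup\Gamma(I_p)\supseteq J_p=[n]$, we have $I_p=[m]$.

Call step $s\in\{1,\dots,p\}$ \emph{opening} if $j_s\notin J_s$, and \emph{closing} if $j_s\in J_s$. For an opening step, let $i_s$ be the first row of $I_s$. By \eqref{eq:corner} and Lemma \ref{L:idle}, the corners are exactly these positions $(i_s,j_s)$. The \emph{history} $H$ of the process consists of the columns $j_s$, the sets $I_s$, and the rows $i_s$ of the opening steps. We consider only histories of positive probability.

The \emph{level} $\ell(v)$ of a row or column $v$ is the least $s$ with $v\in I_s$ or $v\in J_s$ respectively. Since $\Gamma(I_s)\subseteq J_s$,
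\begin{equation}\label{eq:zerolevel}
\ell(j)\le\ell(i)\quad\text{for all }(i,j)\in Z.
\end{equation}
Put $d_s=\int_0^{t_s}dt/r(I(t))$, so that $0=d_0<\dots<d_p$, and write $d(v)=d_{\ell(v)}$. Then \eqref{eq:main} becomes
\begin{equation}\label{eq:bd}
b_{i,j}=d(j)-d(i)\quad\text{at every corner }(i,j).
\end{equation}

\begin{Lemma}\label{L:density}
On the event that the history is $H$, the vector $(d_1,\dots,d_p)$ has density
\begin{equation}\label{eq:density}
\frac{r(I_0)}{r([m])}\prod_{s\ \mathrm{closing}}r(I_s)\prod_{s\ \mathrm{opening}}r_{i_s}\ \prod_{s=1}^pc_{j_s}\cdot e^{-Q},
\end{equation}
where $Q=\sum_{i,j}r_ic_j\bigl(d(j)-d(i)\bigr)_+$.
\end{Lemma}

\begin{proof}
Take the sets $Y_s$ and $I_s$ from $H$. Since $[m]$ is $Y_p$-critical, it is the only such set, and $I(Y_p)=[m]$ whatever the row times are. Suppose that $I(Y_s)=I_s$. At a closing step, either $Y_{s-1}=Y_s$ or Lemma \ref{L:step}(a) applies, so $I(Y_{s-1})=I_{s-1}$ is forced. At an opening step, Lemma \ref{L:step}(b) determines $I(Y_{s-1})$ from the first row of $I_s$.

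Hence the row times are compatible with $H$ exactly when $i_s$ is the first row of $I_s$ for every opening $s$. The sets $I_s$ are nested and $i_s\notin I_{s-1}$, so by memorylessness this has probability $\prod_{s\ \mathrm{opening}}r_{i_s}/r(I_s)$.

Multiply by \eqref{eq:rings} and substitute $t_s-t_{s-1}=r(I_{s-1})(d_s-d_{s-1})$. The Jacobian is
\[
\prod_{s=1}^pr(I_{s-1})=\frac{r(I_0)}{r([m])}\prod_{s=1}^pr(I_s).
\]
Finally, $\sum_s r(I_{s-1})\gamma_{s-1}(d_s-d_{s-1})=Q$, because $i\in I_{s-1}$ and $j\notin J_{s-1}$ together mean that $\ell(i)<s\le\ell(j)$.
\end{proof}

We shall find the same density in the random matrix, with $d$ as a dual solution. The first step is to complete the corners to an assignment.

\subsection{The assignment belonging to a history}
Put $v_s=i_s$ if $s$ is opening and $v_s=j_s$ if $s$ is closing. In both cases $\ell(v_s)=s$.

\begin{Lemma}\label{L:assignment}
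For every history there is an $n$-assignment $u$ with the following properties.
\begin{enumerate}
\item[(a)] The positions of $u$ outside $Z$ are the corners. Every $(i,j)\in u\cap Z$ has $\ell(i)=\ell(j)$, and the rows not used by $u$ have level $0$.
\item[(b)] Draw an arc $i\to j$ for each $(i,j)\in Z$ with $\ell(i)=\ell(j)$, and an arc $j\to i$ for each $(i,j)\in u\cap Z$. Then everything at level $0$ can be reached from the unused rows, and everything at level $s\ge1$ can be reached from $v_s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $I_0$ is $\emptyset$-critical, $|D|-|\Gamma(D)|\le m-n$ for $D\subseteq I_0$, with equality exactly when $D=I_0$. By the deficiency form of Hall's theorem, all but $m-n$ rows of $I_0$ can be matched by zeros, and such a matching uses all of $J_0=\Gamma(I_0)$. Put it in $u$. The set $D$ of rows reachable from the $m-n$ remaining rows consists of these rows and the partners of the columns in $\Gamma(D)$. So equality holds and $D=I_0$. Thus all of level 0 is reached.

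Let $s\ge1$. If $j_s\in Y_{s-1}$, then level $s$ consists of $j_s=v_s$ alone, and we add nothing to $u$. Otherwise put
\[
D_s=I_s\setminus I_{s-1},\qquad G_s=\Gamma(D_s)\setminus\bigl(Y_s\cup\Gamma(I_{s-1})\bigr).
\]
The columns of $G_s$ have level $s$. The ring is effective, so $j_s\notin\Gamma(I_{s-1})$, and for $D\subseteq D_s$ we get
\[
\delta_{Y_s}(I_{s-1}\cup D)=|D|-|\Gamma(D)\cap G_s|-1.
\]
Since $I_s$ is $Y_s$-critical, it follows that
\begin{equation}\label{eq:hall}
|G_s|=|D_s|-1,\qquad |\Gamma(D)\cap G_s|\ge|D|\quad\text{for }D\subsetneq D_s.
\end{equation}
If $s$ is opening, let $h=i_s$. If $s$ is closing, then $j_s\in\Gamma(D_s)$, and we choose $h\in D_s$ with $(h,j_s)\in Z$. By \eqref{eq:hall} and Hall's theorem, $D_s\setminus\{h\}$ can be matched by zeros onto $G_s$. Add this matching and $(h,j_s)$ to $u$.

The row $h$ is reachable from $v_s$. The set $D$ of rows reachable from $h$ through columns of $G_s$ has $|\Gamma(D)\cap G_s|=|D|-1$, so $D=D_s$ by \eqref{eq:hall}. Every column of level $s$ lies in $\Gamma(D_s)$, and is therefore reached too.

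The sets $G_s\cup\{j_s\}$ are the nonempty successive differences of the chain $Y_s\cup\Gamma(I_s)$, which runs from $J_0$ to $[n]$. Hence $u$ uses each column once, and (a) holds by construction.
\end{proof}

\subsection{A sum over trees}
Fix a history. The rows $i_s$ have so far been defined for opening steps only. Now choose a row $i_s\in I_{s-1}$ for each closing step, and put
\[
\pi(s)=\begin{cases}\ell(j_s)>s&\text{if $s$ is opening,}\\ \ell(i_s)<s&\text{if $s$ is closing.}\end{cases}
\]
We call the choice a \emph{tree} if iterating $\pi$ leads from every $s$ to 0. The position $e_s=(i_s,j_s)$ joins the levels $s$ and $\pi(s)$. For a tree, the positions $e_1,\dots,e_p$ therefore form a spanning tree on the levels $0,\dots,p$, and in particular they are distinct. They lie outside $Z$ by \eqref{eq:zerolevel}, since $\ell(i_s)<\ell(j_s)$.

\begin{Lemma}\label{L:trees}
For every history,
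\[
\sum_{\mathrm{trees}}\ \prod_{s\ \mathrm{closing}}r_{i_s}=\frac{r(I_0)}{r([m])}\prod_{s\ \mathrm{closing}}r(I_s).
\]
\end{Lemma}

\begin{proof}
For a row $i$, start at $\ell(i)$ and apply $\pi$ for as long as the current level is an opening step. Call the result $\phi(i)$. Then $\phi(i)=0$ for $i\in I_0$, and otherwise $\phi(i)$ is a closing step with $\phi(i)\ge\ell(i)$. A choice of rows is a tree exactly when the map $s\mapsto\phi(i_s)$ on the closing steps has no cycle. By the directed matrix-tree theorem, the sum equals $\det L$, where $L$ is indexed by the closing steps and
\[
L_{s,s'}=\one[s=s']\,r(I_{s-1})-r\bigl(\{i\in I_{s-1}:\phi(i)=s'\}\bigr).
\]
Let $w_{s'}=r(\phi^{-1}(s'))$, and let $\one$ also denote the all-one column vector. Then $L=U-\one w^T$, where
\[
U_{s,s'}=\one[s=s']\,r(I_{s-1})+r\bigl(\{i\notin I_{s-1}:\phi(i)=s'\}\bigr).
\]
If $s$ is closing and $i\notin I_{s-1}$, then $\phi(i)\ge s$, with equality exactly when $i\in I_s$. So $U$ is triangular with diagonal entries $r(I_s)$. All its row sums equal $r([m])$, so $U^{-1}\one=\one/r([m])$. Since $w^T\one=r([m])-r(I_0)$,
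\[
\det L=(1-w^TU^{-1}\one)\det U=\frac{r(I_0)}{r([m])}\prod_{s\ \mathrm{closing}}r(I_s).\qedhere
\]
\end{proof}

\subsection{A partition of the space of matrices}
For a history $H$ and a tree $T$, let $\Omega(H,T)$ be the event that there are numbers $0=d_0<\dots<d_p$ such that, with $d(v)=d_{\ell(v)}$,
\begin{align*}
a_{i,j}&=d(j)-d(i)\quad\text{at the positions }e_1,\dots,e_p,\\
a_{i,j}&>d(j)-d(i)\quad\text{at all other positions outside }Z.
\end{align*}
The equalities determine the numbers $d_s$ from $A$.

\begin{Lemma}\label{L:disjoint}
On $\Omega(H,T)$, the matrix $A^*$ has entry $d(j)-d(i)$ at each corner $(i,j)$ of $H$, and is zero elsewhere. The events $\Omega(H,T)$ are pairwise disjoint.
\end{Lemma}

\begin{proof}
Call a real function $d'$ on the rows and columns a \emph{potential} if $d'(i)\ge0$ for every row and $d'(j)-d'(i)\le a_{i,j}$ at every position. Its \emph{value} is $\sum_jd'(j)-\sum_id'(i)$. The cost of an $n$-assignment is at least this value. Equality holds exactly when $d'(j)-d'(i)=a_{i,j}$ on the assignment and $d'$ vanishes on the unused rows.

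On $\Omega(H,T)$, the function $d$ is a potential by \eqref{eq:zerolevel}, and it gives equality for the assignment $u$ of Lemma \ref{L:assignment}. So $u$ is optimal, which proves the first claim, and $d$ has maximal value.

We claim that $d$ is the pointwise largest potential of maximal value. Let $d'$ be another one, and put $f=d'-d$. Since $d'$ also gives equality for $u$, the function $f$ vanishes on the unused rows, and $f(i)=f(j)$ for $(i,j)\in u$. Moreover $f(j)\le f(i)$ whenever $a_{i,j}=d(j)-d(i)$. Thus $f$ does not increase along the arcs of Lemma \ref{L:assignment}(b), and $f\le0$ on level 0. If $f\le0$ on level $\pi(s)$, then the position $e_s$ gives $f(v_s)\le0$, and hence $f\le0$ on level $s$. As $T$ is a tree, $f\le0$ everywhere.

Consequently $d$ is determined by $A$ without reference to $H$ or $T$. No level is empty, so $d$ determines $p$, the levels, and the sets $I_s$. The set $\{e_1,\dots,e_p\}$ consists of the positions outside $Z$ with $a_{i,j}=d(j)-d(i)$. In the spanning tree that they form, $e_s$ is the first edge on the path from $s$ to 0. Hence $A$ determines every $i_s$ and $j_s$, and with them $H$ and $T$.
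\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for $k=n<m$]
The linear map from $(d_1,\dots,d_p)$ to the entries at $e_1,\dots,e_p$ is given by the reduced incidence matrix of a tree, so it has determinant $\pm1$. Each of these entries contributes the density $r_ic_j\exp(-r_ic_j(d(j)-d(i)))$. Every other position outside $Z$ satisfies its inequality with probability $\exp(-r_ic_j(d(j)-d(i))_+)$. The positions in $Z$ contribute nothing to $Q$, by \eqref{eq:zerolevel}. Hence on $\Omega(H,T)$ the vector $(d_1,\dots,d_p)$ has density
\[
e^{-Q}\prod_{s=1}^pr_{i_s}c_{j_s}.
\]
By Lemma \ref{L:trees}, the sum of these densities over $T$ is \eqref{eq:density}.

By Lemma \ref{L:density}, the densities \eqref{eq:density} have total mass 1 when summed over $H$. So the disjoint events $\Omega(H,T)$ have total probability 1, and the pair $(H,d)$ read from the matrix has the same distribution as the pair read from the urn process. By Lemma \ref{L:disjoint} and \eqref{eq:bd}, $A^*$ and $B$ are the same function of this pair.
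\end{proof}

\subsection{The general case}\label{S:general}

\begin{proof}[Proof of Theorem \ref{T:main}]
Adjoin a set $P$ of $n-k$ rows consisting of zeros, and one row $*$ without zeros, all of weight $\epsilon$. There are now $m+n-k+1>n$ rows, so the theorem holds for $n$-assignments in the enlarged matrix. We mark its data with a tilde. Realize the entries of row $*$ and the times of the new rows as fixed random variables divided by $\epsilon$, and let $\epsilon\to0$.

Every $k$-assignment of $A$ extends at no cost through $P$, and every $n$-assignment avoiding $*$ contains a $k$-assignment of $A$. Almost surely, row $*$ is too expensive to be used when $\epsilon$ is small. Then $\tilde A^*$ is $A^*$ with rows of zeros appended.

If $I$ meets $P$, then $\tilde\Gamma(I)=[n]$ and $\tilde\delta_Y(I)\le0$. For $I\subseteq[m]$ we have
\[
\tilde\delta_Y(I\cup\{*\})=\delta_Y(I),\qquad\tilde\delta_Y(I)=\delta_Y(I)-1.
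\]
For small $\epsilon$ the new rows are drawn after all the old ones. Then $\tilde\xi=\xi$, so the corners are unchanged. If $I(Y)$ exists, then $I(Y)\cup\{*\}$ is a critical subset of $\tilde S(Y)$, and so equals $\tilde I(Y)$. If $I(Y)$ does not exist, then $\tilde I(Y)$ must meet $P$, and the integrand in \eqref{eq:main} vanishes. Thus $\tilde b_{i,j}$ is given by \eqref{eq:main} with denominator $r(I(t))+\epsilon$, and converges to $b_{i,j}$. The equality in distribution passes to these almost sure limits.
\end{proof}

\section{Some consequences of the theorem}\label{S:consequences}

We first check that the Main Theorem contains the known formula for the expectation \cite{LW04,LW03,W05a}.

\begin{Cor}
$\E C$ is the expected area of $R$. For unit weights this is \eqref{eq:cover}.
\end{Cor}

\begin{proof}
Write the integrand in \eqref{eq:main} as $f_j(Y(t))$. The probability that $y_j\le t<y_j'$ is $tc_je^{-c_jt}$, which is $t$ times the density of $y_j$. By independence, column $j$ of $B$ therefore has expected sum $\E[y_jf_j(Y(y_j))]$.

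For fixed $Y'\ni j$, the time $\xi(Y')$ is a stopping time for the drawing of the rows. At that time $I(Y')$ is known, and none of its rows has been drawn. By Lemma \ref{L:step} and memorylessness, $\E f_j(Y')=\E[\xi(Y'\setminus\{j\})-\xi(Y')]$. Hence $\E C$ is the expectation of the sum over $j$ of $y_j$ times the drop of $\xi(Y(t))$ at $y_j$. This sum is the area of $R$.

For unit weights, the time during which exactly $i$ rows have been drawn has mean $1/(m-i)$ and is independent of their order. The same holds for the columns, and \eqref{eq:cover} follows.
\end{proof}

The whole distribution of $C$ is also governed by coverings. For $1\le s<p$, let $\al_s$ be the covering formed by the rows outside $I_s$ and the columns of $J_s$. Let $\lambda(\al)$ be the total rate of the entries not covered by $\al$.

\begin{Thm}\label{T:laplace}
For every $Z$, the cost $C$ is distributed as
\[
\sum_{s=1}^{p-1}\frac{k-|\al_s|}{\lambda(\al_s)}\,W_s,
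\]
where the $W_s$ are independent exponentials of mean $1$, independent of the chain $(\al_s)$. Hence, for $\theta\le0$,
\[
\E e^{\theta C}=\E\prod_{s=1}^{p-1}\Bigl(1-\theta\,\frac{k-|\al_s|}{\lambda(\al_s)}\Bigr)^{-1}.
\]
This is a rational function, and each of its poles has the form $\lambda(\al)/(k-|\al|)$ for a covering $\al$ of size less than $k$.
\end{Thm}

\begin{proof}
No column of $B$ accumulates cost before $t_1$ or after $t_p$. Between $t_s$ and $t_{s+1}$, those that do are the columns of $Y_s\setminus J_s$, each at speed $1/r(I_s)$. Since $\delta_{Y_s}(I_s)=0$, their number is $|Y_s\cup\Gamma(I_s)|-|J_s|=k-|\al_s|$. Given the row times and $j_1,\dots,j_p$, the gaps $t_{s+1}-t_s$ are independent exponentials of rates $\gamma_s$, by \eqref{eq:rings}. Finally, $r(I_s)\gamma_s=\lambda(\al_s)$.
\end{proof}

\begin{Example}
For $C_3$ there are five possible patterns of first and second rings. Summing over them gives
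\[
\E e^{\theta C_3}=\frac{6(162-90\theta+16\theta^2-\theta^3)}{(4-\theta)(3-\theta)^5},
\]
which agrees with the value computed by recursion in \cite{W26}.
\end{Example}

\subsection{The effect of zeros on the individual entries}
From now on all weights are 1, the letter $K$ denotes absolute constants, and $\be=\be(t)=1-e^{-t}$. We shall use the elementary bound
\begin{equation}\label{eq:binomial}
\E\frac1{(M+1)\cdots(M+l)}\le\frac1{(n'+1)\cdots(n'+l)\,\be^l}
\quad\text{for }M\sim\mathrm{Bin}(n',\be).
\end{equation}

In a given matrix, inserting zeros may make some columns pay more. In distribution this does not happen.

\begin{Thm}\label{T:variance}
For every $Z$, the vector of column sums of $A^*$ is stochastically dominated by the corresponding vector for the matrix without zeros. Moreover, $\Var C\le K/n$ for all $k,m,n$ and $Z$.
\end{Thm}

\begin{proof}
If $I(t)$ exists, then $m\ge|I(t)|\ge m-k+N(t)$. So the integrand in \eqref{eq:main} is at most $\one[N(t)\le k]/(m-k+N(t))$, which is its value for empty $Z$. This proves the first claim.

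Given all entries except one nonzero entry $a$, the cost is a constant plus $\min(a,\Delta)$ for some $\Delta\in[0,\infty]$, and $a$ is used when $a<\Delta$. Since
\[
\frac{d}{d\Delta}\Var\min(a,\Delta)=2e^{-\Delta}(\Delta-1+e^{-\Delta})\le\Delta^2e^{-\Delta},
\]
the conditional variance is at most $\E(a^2\one[a<\Delta])$. By the Efron--Stein inequality, $\Var C$ is at most the expected sum of the squares of the entries of $A^*$. The Main Theorem, Minkowski's inequality and \eqref{eq:binomial} now give
\[
\Var C\le n\,\E\Bigl(\int_{y_1}^{y_1'}\frac{dt}{N(t)}\Bigr)^2
\le n\Bigl(\int_0^\infty\frac{\sqrt{2te^{-t}}}{n\be}\,dt\Bigr)^2=\frac Kn.\qedhere
\]
\end{proof}

In particular, the limits of expected costs found in \cite[Section 6]{LW00}, such as $\pi^2/24$ for zeros outside a quarter-circle, are also limits in probability.

\section{Asymptotic consequences}\label{S:asymptotics}

In this section we identify $C_n$ with the integral in \eqref{eq:classical}, and write $g=N_1(t)/N(t)$ for its integrand. Thus $C_n$ is an explicit symmetric function of the independent pairs $V_j=(y_j,y_j')$.

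\subsection{The rate of convergence to the normal distribution}
W\"astlund \cite{W05b,W10} proved that
\begin{equation}\label{eq:var}
\Var C_n=\sigma^2/n+O(n^{-2}),\qquad\sigma^2=4\zeta(2)-4\zeta(3).
\end{equation}
A Gaussian limit for $C_n$ is conjectured in \cite{W26}. Mordant's theorem \cite{M26} gives this limit for uniform entries, without a rate.

\begin{Thm}\label{T:clt}
With $\Phi$ the standard normal distribution function,
\[
\sup_x\bigl|\Pr\bigl(\sqrt n\,(C_n-\zeta(2))\le\sigma x\bigr)-\Phi(x)\bigr|\le\frac K{\sqrt n}.
\]
\end{Thm}

\begin{proof}
We use van Zwet's theorem \cite[Theorem 1.1]{vZ84}. Let $F$ be a symmetric function of independent identically distributed variables $V_1,\dots,V_n$, with mean 0 and variance 1. Let $D_jF$ be $F$ minus its conditional expectation given all variables except $V_j$. The theorem states that
\begin{equation}\label{eq:zwet}
\sup_x|\Pr(F\le x)-\Phi(x)|\le K\Bigl(n\,\E\bigl|\E(F\mid V_1)\bigr|^3+n^{5/2}\,\E(D_1D_2F)^2\Bigr).
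\end{equation}
We may assume that $n\ge3$. We shall show that
\begin{equation}\label{eq:needed}
\|\E(C_n\mid V_1)-\E C_n\|_3=O(n^{-1}),\qquad\|D_1D_2C_n\|_2=O(n^{-2}).
\end{equation}
Together with \eqref{eq:var} and \eqref{eq:zwet}, this gives the bound $K/\sqrt n$ for the standardized $C_n$. Replacing the mean by $\zeta(2)$ and the variance by $\sigma^2/n$ adds an error $O(n^{-1/2})$.

Fix $t$, and put $\chi_j=\one[y_j\le t]$, $\eta_j=\one[y_j\le t<y_j']$ and $q=te^{-t}/\be$. Given which columns have rung, their $\eta_j$ are independent Bernoulli variables of mean $q$. As $t\to0$ we have $\be\sim t$ and $1-q\sim t/2$, and $q$ decays exponentially as $t\to\infty$. A superscript on $g$ or $N$ lists columns that are left out.

We have $g-g^{(1)}=\chi_1(\eta_1-g^{(1)})/(N^{(1)}+1)$, and therefore
\[
\E(g-g^{(1)}\mid V_1)=\chi_1(\eta_1-q)\frac{1-e^{-nt}}{n\be}+\chi_1qe^{-(n-1)t}.
\]
The $L^3$ norm of this is at most $(\be q(1-q))^{1/3}/(n\be)+e^{-(n-1)t}$, whose integral over $t$ is $O(1/n)$. Since $g^{(1)}$ is independent of $V_1$, the first estimate in \eqref{eq:needed} follows from Minkowski's inequality.

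Next, with $M=N^{(1,2)}$,
\begin{equation}\label{eq:second}
g-g^{(1)}-g^{(2)}+g^{(1,2)}=\chi_1\chi_2\,\frac{2g^{(1,2)}-\eta_1-\eta_2}{(M+1)(M+2)}.
\end{equation}
The operator $D_1D_2$ is an orthogonal projection which annihilates the last three terms on the left. So $\|D_1D_2g\|_2$ is at most the norm of \eqref{eq:second}. Given $\chi_1=\chi_2=1$ and a value $M\ge1$, the numerator has mean zero and variance at most $6q(1-q)$. For $M=0$ the fraction is at most 1 in absolute value. By \eqref{eq:binomial} with $l=4$, we have $\E[((M+1)(M+2))^{-2}]\le6(n\be)^{-4}$. Hence
\[
\|D_1D_2g\|_2\le\frac{6\sqrt{q(1-q)}}{n^2\be}+\be e^{-(n-2)t/2}.
\]
Both terms have integral $O(n^{-2})$, which proves the second estimate.
\end{proof}

\subsection{Large deviations}
A large deviation function for matching on the complete graph was derived non-rigorously in \cite{MPS19}. For the assignment problem, \eqref{eq:classical} leads to a proof of a large deviation principle.

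Let $\nu_0$ be the law of $V_1$, which has density $e^{-y'}$ on $\{0<y<y'\}$. For a probability measure $\nu$ on this set, let $\KL(\nu)$ be its relative entropy with respect to $\nu_0$, and put
\[
\Psi(\nu)=\int_0^\infty g_\nu(t)\,dt,\qquad g_\nu(t)=\frac{\nu(y\le t<y')}{\nu(y\le t)},
\]
again with $0/0=0$. Then $C_n=\Psi(L_n)$, where $L_n$ is the empirical measure of $V_1,\dots,V_n$.

\begin{Thm}\label{T:ldp}
The sequence $C_n$ satisfies the large deviation principle with speed $n$ and good rate function
\[
\mathcal I(x)=\lim_{\rho\downarrow0}\ \inf\{\KL(\nu):|\Psi(\nu)-x|<\rho\}.
\]
\end{Thm}

\begin{proof}
In Theorem \ref{T:laplace} there are fewer than $2n$ terms. A covering with $i$ rows and $j$ columns has coefficient $(n-i-j)/((n-i)(n-j))\le1/n$. So $\E e^{nC_n/2}\le4^n$, and the sequence is exponentially tight. It therefore suffices \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ} to show that the lower and upper limits of $n^{-1}\log\Pr(|C_n-x|<\rho)$ both tend to $-\mathcal I(x)$ as $\rho\downarrow0$.

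For the lower bound, let $\KL(\nu)<\infty$ and $|\Psi(\nu)-x|<\rho$, and sample the $V_j$ from $\nu$. For each $t$ we have $g\to g_\nu(t)$ almost surely, and $\E g=g_\nu(t)\Pr(N(t)>0)$. Hence $\E|g-g_\nu(t)|$ tends to zero and is at most $2g_\nu(t)$. By dominated convergence, $\Psi(L_n)\to\Psi(\nu)$ in probability. The log-likelihood ratio of the sample, divided by $n$, tends to $\KL(\nu)$. Changing measure back to $\nu_0$ gives $\Pr(|C_n-x|<\rho)\ge e^{-n\KL(\nu)-o(n)}$.

For the upper bound, divide the plane into squares of side $\epsilon=n^{-1/10}$. The \emph{type} of the sample records the number of points in each square. We may assume that $\sum_jy_j'\le n^{11/10}$, since the complement has probability at most $4^n\exp(-n^{11/10}/2)$. Then at most $n^{4/5}$ points have $y'>n^{3/10}$, and the others lie in $O(n^{4/5})$ squares. Only polynomially many squares are available, so there are $\exp(O(n^{4/5}\log n))$ types.

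Given a type, let $\nu$ be the measure that gives each square its empirical mass and is proportional to $\nu_0$ within it. The likelihood ratio is constant on the type, so the type has probability at most $e^{-n\KL(\nu)}$. We compare $\Psi(\nu)$ with $\Psi(L_n)$. Let $f_l$ and $f_l'$ be the numbers of first and second rings up to time $l\epsilon$. For $(l-1)\epsilon\le t\le l\epsilon$, both $g_\nu(t)$ and $g_{L_n}(t)$ differ from their common value at $l\epsilon$ by at most
\[
\frac{(f_l-f_{l-1})+(f_l'-f_{l-1}')}{f_l}\le\frac{f_l-f_{l-1}}{f_l}+\frac{f_l'-f_{l-1}'}{f_l'}.
\]
The sequences $f_l$ and $f_l'$ are nondecreasing integers bounded by $n$, so each fraction on the right sums over $l$ to at most $1+\log n$. Thus $|\Psi(\nu)-C_n|\le4\epsilon(1+\log n)\to0$. Summing over the types, the upper limit is at most $-\inf\{\KL(\nu):|\Psi(\nu)-x|<2\rho\}$.
\end{proof}

\section{Remarks}

For $k=n<m$ the proof gives more than Theorem \ref{T:main}. It identifies the joint distribution of $A^*$ and the largest optimal dual solution. Measured on the clock $\int dt/r(I(t))$, the dual variable of a row is the time at which it joins $I(t)$, and that of a column is the time at which it is closed.

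Theorems \ref{T:clt} and \ref{T:ldp} are proved only for $k=m=n$ without zeros. For general $Z$ we have the exact distribution and the bound of Theorem \ref{T:variance}, but no central limit theorem.

Finally, W\"astlund \cite{W26} conjectures that, for matrices without zeros, the moment generating function of the cost has no complex zero of smaller modulus than its first pole. Theorem \ref{T:laplace} writes this function as an average of products that have no zeros, but we have not been able to deduce the conjecture from it.

\begin{thebibliography}{99}

\bibitem{A01} D. Aldous, The $\zeta(2)$ limit in the random assignment problem, \emph{Random Structures Algorithms} 18 (2001), 381--418.

\bibitem{AS02} S. E. Alm and G. B. Sorkin, Exact expectations and distributions for the random assignment problem, \emph{Combin. Probab. Comput.} 11 (2002), 217--248.

\bibitem{BCR02} M. W. Buck, C. S. Chan and D. P. Robbins, On the expected value of the minimum assignment, \emph{Random Structures Algorithms} 21 (2002), 33--58.

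\bibitem{CS99} D. Coppersmith and G. B. Sorkin, Constructive bounds and exact expectations for the random assignment problem, \emph{Random Structures Algorithms} 15 (1999), 113--144.

\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

\bibitem{EW04} R. Ehrenborg and S. van Willigenburg, Enumerative properties of Ferrers graphs, \emph{Discrete Comput. Geom.} 32 (2004), 481--492.

\bibitem{LW00} S. Linusson and J. W\"astlund, A generalization of the random assignment problem, arXiv:math/0006146.

\bibitem{LW04} S. Linusson and J. W\"astlund, A proof of Parisi's conjecture on the random assignment problem, \emph{Probab. Theory Related Fields} 128 (2004), 419--440.

\bibitem{LW03} S. Linusson and J. W\"astlund, A proof of a conjecture of Buck, Chan and Robbins on the random assignment problem, arXiv:math/0307357.

\bibitem{LW07} S. Linusson and J. W\"astlund, Completing a $k-1$ assignment, arXiv:math/0410347.

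\bibitem{MPS19} E. M. Malatesta, G. Parisi and G. Sicuro, Fluctuations in the random-link matching problem, arXiv:1905.08529.

\bibitem{M26} G. Mordant, A central limit theorem for the random assignment problem, arXiv:2608.05123.

\bibitem{NPS05} C. Nair, B. Prabhakar and M. Sharma, Proofs of the Parisi and Coppersmith--Sorkin random assignment conjectures, \emph{Random Structures Algorithms} 27 (2005), 413--444.

\bibitem{P98} G. Parisi, A conjecture on random bipartite matching, arXiv:cond-mat/9801176.

\bibitem{vZ84} W. R. van Zwet, A Berry--Esseen bound for symmetric statistics, \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984), 425--440.

\bibitem{W05a} J. W\"astlund, A proof of a conjecture of Buck, Chan, and Robbins on the expected value of the minimum assignment, \emph{Random Structures Algorithms} 26 (2005), 237--251.

\bibitem{W05b} J. W\"astlund, The variance and higher moments in the random assignment problem, Link\"oping Studies in Mathematics, 2005.

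\bibitem{W10} J. W\"astlund, The mean field traveling salesman and related problems, \emph{Acta Math.} 204 (2010), 91--150.

\bibitem{W11} J. W\"astlund, The blind passenger and the assignment problem, \emph{Combin. Probab. Comput.} 20 (2011), 467--480.

\bibitem{W26} J. W\"astlund, Moment generating functions in combinatorial optimization: Bipartite matching, arXiv:2602.07563.

\end{thebibliography}

\end{document}
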